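\documentclass{siamltex}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\bn}{\mathbf n}
\newcommand{\bu}{\mathbf u}
\newcommand{\bU}{\mathbf U}
\newcommand{\bF}{\mathbf F}
\newcommand{\bP}{\mathbf P}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\sC}{\mathsf C}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{remark}{Remark}[section]
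\numberwithin{equation}{section}

\begin{document}

\title{Surface Navier--Stokes equations driven by normal forces: Exact controllability and singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study an inextensible viscous fluid layer that forms a closed hypersurface in $\R^{d+1}$, $d\ge2$, and is acted on by a normal force only. This scalar force is shown to steer every smooth state exactly, in any prescribed time, to every other smooth state with the same area and isotopy class. In particular, the lateral flow on an evolving surface is exactly controllable by the shape of the surface. No smallness is assumed, and the target need not lie on an uncontrolled trajectory. For $d=3$ we also show that every point singularity of the Euclidean Navier--Stokes equations with polynomial bounds and a flat force occurs on a smoothly moving hypersurface with no tangential force, starting from any initial state.
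\end{abstract}

\section{Introduction}
Thin viscous films and lipid membranes are commonly described by the Navier--Stokes equations on a surface that moves with the fluid. The model goes back to Scriven \cite{Scriven}, and modern derivations are given in \cite{KLG,JOR}. If the surface is unknown and resists bending, local well-posedness is known \cite{WZZ,Membrane}. If its normal velocity is prescribed, one is left with the \emph{tangential} surface Navier--Stokes equations. For two-dimensional surfaces Olshanskii, Reusken and Zhiliakov \cite{ORZ} proved that a weak formulation of these equations is globally well-posed. They also computed lateral flows that are caused by the deformation of the surface alone. It is natural to ask \emph{which} flows can be produced in this way.

This is a controllability problem. For the Navier--Stokes equations on a \emph{fixed} closed surface, Coron and Fursikov \cite{CF} proved global exact controllability to trajectories by a localized tangential force, and Agrachev and Sarychev \cite{AS} studied forces with finitely many modes. In three-dimensional domains one scalar component of the force gives local null controllability \cite{CL}. Global results with a scalar control appear in the very recent preprints \cite{Scalar1,Scalar2}. In all these works the control pushes the fluid in a direction in which it can flow. A pressure difference across a membrane does not. It reaches the lateral flow only through the geometry, and for a sphere at rest it has no effect on the vorticity at the linear level. We know of no controllability result, local or approximate, for the surface Navier--Stokes equations with a normal control.

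A related question is whether a smooth motion can make the lateral flow singular. In $\R^3$, blowup with a smooth force was obtained by OpenAI \cite{OpenAI}; see Lei and Ren \cite{LR2,LR3} for an exposition and a simplified proof. In that construction the force cannot vanish near the singular point \cite{CIV}. According to \cite{LR3}, Alp\"oge and Buckmaster have announced an unforced singularity of a different kind, arising from particular initial data. These results concern a fixed flat geometry.

Our main result, Theorem~\ref{thm:control}, answers the first question completely in the smooth category. Take two isotopic closed hypersurfaces of equal area, each carrying a smooth velocity field with zero surface divergence. Then a smooth normal force drives the first state \emph{exactly} to the second in any given time. Area and isotopy class are conserved, so the hypotheses are necessary. The force acts on the whole surface; localized controls are not considered. Theorem~\ref{thm:sing} addresses the second question. It transfers any Euclidean point singularity with the properties in Definition~\ref{def:sing} to a closed hypersurface in $\R^4$ that stays smooth. There is no tangential force, and the fluid may start from rest. The work \cite{OpenAI,LR2,LR3} serves only as a source of such singularities and is not used in any proof.

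Several ingredients of the method are classical. Fast oscillations generate Lie brackets \cite{KJ,Liu}. The net effect of a cycle of shapes is the curvature of a connection \cite{SW}, and the mean effect of waves on a flow includes a vortex force \cite{CrL}. Control and parabolic smoothing are alternated on intervals that accumulate at the final time, as in \cite{LeR}. The new point is the analysis of the brackets for this system. A short surface wave produces a drift and a viscous drag, and the drag depends on the direction of the wave wherever the surface is neither minimal nor umbilic. This lets us generate any tangential force by solving one coercive elliptic problem, at a polynomial cost.

Section~\ref{s:model} states the equations and moves them to a fixed manifold. Section~\ref{s:prelim} contains the parabolic estimates, an averaging lemma and the computation of the brackets. Exact controllability is proved in section~\ref{s:control}, and singular solutions are treated in section~\ref{s:sing}.

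\section{Surface Navier--Stokes equations with a normal force}\label{s:model}
Let $d\ge2$. Smooth means $C^\infty$. A \emph{surface} is a smooth closed connected hypersurface $\Gamma$ embedded in $\R^{d+1}$, and its $d$-dimensional measure is called its area. We write $\bn$ for the outer normal, $\bP=\mathbf I-\bn\bn^T$, $H=\nabla_\Gamma\bn$ and $\kappa=\tr H$. The trace-free part of $H$ on the tangent space is $H^\circ$. For $\bu:\Gamma\to\R^{d+1}$, extended arbitrarily off $\Gamma$, let $\nabla_\Gamma\bu=\bP\nabla\bu\,\bP$. Its symmetric part is $E_s(\bu)$ and its trace is $\Div_\Gamma\bu$.

Let $\Gamma(t)$ move with normal velocity $V$. A fluid layer of unit density and viscosity $\mu>0$, subject to the normal force $b\bn$, satisfies \cite{KLG,JOR}
\begin{equation}\label{full}
\dot\bu=-\nabla_\Gamma\pi+2\mu\Div_\Gamma E_s(\bu)+\pi\kappa\bn+b\bn,\qquad \Div_\Gamma\bu=0,\qquad \bu\cdot\bn=V .
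\end{equation}
The dot is the material derivative and $\pi$ is the surface pressure. A \emph{state} is a pair $(\Gamma,\bu)$ with $\bu$ smooth and $\Div_\Gamma\bu=0$. With $\bu=\bu_T+V\bn$, the system splits into the tangential equations
\begin{equation}\label{tang}
\bP\dot\bu=-\nabla_\Gamma\pi+2\mu\bP\Div_\Gamma E_s(\bu),\qquad \Div_\Gamma\bu_T=-\kappa V,
\end{equation}
and the normal equation
\begin{equation}\label{normal}
b=\dot V+\bu_T\cdot\nabla_\Gamma V-\bu_T\cdot H\bu_T+2\mu\,E_s(\bu):H-\pi\kappa ,
\end{equation}
cf.\ \cite{JOR,ORZ}. We may therefore choose any motion of constant area, solve \eqref{tang}, and read off $b$ from \eqref{normal}. From now on the motion is the control.

\subsection{Formulation on a fixed manifold}
Let $X(t):M\to\Gamma(t)$ be a smooth parametrization and $g=\dd X\cdot\dd X$ the induced metric. We use $g$ to raise and lower indices ($\sharp$, $\flat$), and we write $\cL_v$ for the Lie derivative and $\iota_v$ for the interior product. Define a vector field $v$ and two one-forms on $M$ by
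\[
\bu\circ X=\partial_tX+\dd X(v),\qquad \beta=\partial_tX\cdot\dd X,\qquad m=(\bu\circ X)\cdot\dd X .
\]
The material derivative is $\partial_t+\cL_v$. It commutes with $\dd$ and maps $X$ to $\bu\circ X$. Hence it maps $g$ to the pullback of $2E_s(\bu)$, and $m$ to $\dot\bu\cdot\dd X+\frac12\dd|\bu|^2$. With $q=\pi+m(v)-\frac12|\bu|^2$, Cartan's formula turns \eqref{tang} into
\begin{equation}\label{pull}
\begin{gathered}
\partial_tm+\iota_v\dd m+\dd q=\mu\Div_gS,\qquad \tr_gS=0,\\
\text{where}\quad S=\partial_tg+\cL_vg,\quad v^\flat=m-\beta .
\end{gathered}
\end{equation}

We remove the pressure by working with \emph{classes} of one-forms modulo exact forms, and write $\equiv$ for equality of classes. The pullback of classes is the adjoint of the surface Piola transform, which is used in \cite{ORZ} to identify the solenoidal fields on different surfaces. It has the same advantage: the state space does not depend on the shape. Fix a metric $g_0$ on $M$, and let $\|\cdot\|_k$ be the corresponding $H^k$ norm of tensor fields. The space $\cH^k$ of classes of $H^k$ forms is given the norm
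\[
\|m\|_k^2=\|\dd m\|_{k-1}^2+\|m_{\rm harm}\|_0^2,\qquad k\ge1,
\]
where $m_{\rm harm}$ is the $g_0$-harmonic part. By Hodge theory it is equivalent to the quotient norm. We denote by $\PP_gm$ the unique vector field with $\Div_g\PP_gm=0$ and $(\PP_gm)^\flat\equiv m$. The map $\PP_g:\cH^k\to H^k$ is bounded.

The area constraint is removed by a dilation. Fix $A_0>0$ and set $\hat X=(A_0/|X(M)|)^{1/d}X$. An embedding is \emph{normalized} if $\hat X=X$. Any path of embeddings $X(t)$ is allowed as a control, and the fluid lives on $\hat X(t)(M)$. Accordingly $g=\dd\hat X\cdot\dd\hat X$. For a variation $\xi:M\to\R^{d+1}$ of $X$, let $h_X\xi=D_Xg[\xi]$, and let $\alpha_X\xi$ be the unique vector field with
\begin{equation}\label{alpha}
(\alpha_X\xi)^\flat\equiv D_X\hat X[\xi]\cdot\dd\hat X,\qquad \Div_g(\alpha_X\xi)=\tfrac12\tr_g(h_X\xi).
\end{equation}
It exists because the area of $\hat X$ is constant, so that the last term has mean zero. The constraint in \eqref{pull} now says that $v=\PP_gm-\alpha_X\partial_tX$. Thus \eqref{tang} is equivalent to the following equation for the class $m$:
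\begin{equation}\label{main}
\partial_tm=\cA_gm+Q_g(m,m)+G(X,m)\partial_tX,
\end{equation}
where
\begin{equation}\label{ops}
\begin{aligned}
\cA_gm&=\mu\Div_g\cL_{\PP_gm}g,& Q_g(m,m')&=-\iota_{\PP_gm}\dd m',\\
G(X,m)\xi&=\cO_m(\alpha_X\xi)+\mu\Div_g(h_X\xi),\qquad& \cO_mj&=\iota_j\dd m-\mu\Div_g\cL_jg .
\end{aligned}
\end{equation}
The \emph{residual} $\cR(X,m)$ is the left-hand side of \eqref{main} minus the right-hand side.

Set $s=d+1$. The operators in \eqref{ops} are built from products, smooth pointwise functions, derivatives and the inverse Laplacian of $g$. Hence, for $k\ge s$, the right-hand side of \eqref{main} is a $C^\infty$ function of $(X,\partial_tX,m)\in H^{k+3}\times H^{k+3}\times\cH^{k+2}$, with $X$ an embedding, and takes values in $\cH^k$. It is a polynomial of degree two in $(\partial_tX,m)$.

\begin{remark}\rm
On a round sphere, $G(X,0)\xi$ has the form $\Div_g(\psi g+\nabla^2\phi)$ with scalar $\psi,\phi$, and this form is exact. The linearization of \eqref{main} at a sphere at rest therefore does not contain the control at all.
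\end{remark}

\section{Preliminaries}\label{s:prelim}
For a field or class $f$ that depends on $t$ in an interval $I$, we write
\[
|f|_r=\max_{i\le r}\,\sup_{t\in I}\|\partial_t^if(t)\|_r .
\]
The final time $T>0$ is fixed and $\tau=T-t$. Let $f$ be smooth for $t<T$ close to $T$. We call $f$ \emph{moderate} if each norm $\|\partial_t^if\|_k$ is $O(\tau^{-p})$ for some $p=p(i,k)$. We call it \emph{negligible} if each of these norms is $O(\tau^p)$ for every $p$. Negligible quantities extend smoothly to $t=T$, and their products with moderate ones are negligible.

\subsection{Some uniform estimates}
On a compact interval $I$ with left endpoint $t_0$ consider
\begin{equation}\label{gen}
\partial_tm=\cA_gm+Q_g(m,m)+\iota_\alpha\dd m+y,
\end{equation}
with arbitrary smooth metrics $g(t)$, vector fields $\alpha(t)$ and classes $y(t)$. Equation \eqref{main} has this form, with $\alpha=\alpha_X\partial_tX$. In this subsection $C_k$ depends on $k$, $\mu$ and bounds for $g(t)$, $g(t)^{-1}$ in $C^{k+3}(M)$. It does \emph{not} depend on time derivatives of $g$.

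Let $\tilde m$ be smooth with residual $f$ in \eqref{gen}, and let $m$ be a smooth solution. Then $e=m-\tilde m$ satisfies
\begin{equation}\label{err}
\partial_te=\cA_ge+\iota_\alpha\dd e+Q_g(\tilde m,e)+Q_g(e,\tilde m)+Q_g(e,e)-f .
\end{equation}
The Weitzenb\"ock formula gives $\cA_ge=-\mu\,\delta_g\dd e+2\mu\Ric(\PP_ge)$, where $\delta_g$ is the codifferential. We apply $\dd$ to \eqref{err} and take the $H^{k-1}$ product with $\dd e$, for $k\ge s$. The leading term is $-\mu$ times the Hodge Laplacian of $\dd e$. Its principal part is scalar, so G{\aa}rding's inequality applies. The transport term becomes $\cL_\alpha\dd e$ and contributes at most $C_k\|\alpha\|_{C^k}\|e\|_k^2$ after an integration by parts. Each quadratic term $Q$ contributes at most $C_k\|Q\|_{k-1}\|e\|_{k+1}$, and
\[
\|Q_g(m,m')\|_{k-1}\le C_k\big(\|m\|_s\|m'\|_k+\|m\|_k\|m'\|_s\big).
\]
The time derivative of the harmonic part is bounded by the $L^2$ norms of the terms in \eqref{err}. Young's inequality yields
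\begin{equation}\label{energy}
\frac{d}{dt}\|e\|_k^2+\frac{\|e\|_{k+1}^2}{C_k}\le C_k\big(1+\|\alpha\|_{C^k}+\|\tilde m\|_k^2+\|e\|_s^2\big)\|e\|_k^2+2\|f\|_k\|e\|_k .
\end{equation}

\begin{lemma}\label{lem:stab}
Let $m_0$ be a smooth class, $\Theta=\int_I(1+\|\alpha\|_{C^s}+\|\tilde m\|_s^2)\,dt$, and
\[
E=\exp\big(C_s(\Theta+1)\big)\Big(\|m_0-\tilde m(t_0)\|_s+\int_I\|f\|_s\,dt\Big).
\]
If $E^2|I|<1$, then \eqref{gen} has a unique smooth solution on $I$ with $m(t_0)=m_0$, and $\|m-\tilde m\|_s\le E$ on $I$.
\end{lemma}
\begin{proof}
Choose representatives of $m_0$ and $y$, and add the exact form $-\mu\,\dd\delta_gm$ to the right-hand side of \eqref{gen}. The result is a heat equation for a one-form, with smooth coefficients and a nonlinearity that is locally Lipschitz from $H^k$ to $H^{k-1}$ for all $k\ge s$. By the standard theory of semilinear parabolic equations \cite[Chapter~15]{Taylor}, it has a smooth solution for a time that, for given coefficients, depends only on the $H^s$ norm of the initial form. So \eqref{gen} has a smooth solution for as long as $\|m\|_s$ is bounded. Uniqueness follows from \eqref{energy}. As long as $\int_{t_0}^t\|e\|_s^2\le1$, Gronwall's lemma and \eqref{energy} give $\|e\|_s\le E$. Since $E^2|I|<1$, this integral never reaches $1$.
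\end{proof}

\begin{lemma}\label{lem:smooth}
Let $k>s$, $R\ge2$ and $R^{-1}\le|I|\le1$. Assume that $\|\alpha\|_{C^k},\|\tilde m\|_k\le R$ and $\|e\|_s,\|f\|_k\le\eps\le1$ on $I$. Then $\|e\|_k\le C_kR^{2(k-s)}\eps$ on the last two thirds of $I$.
\end{lemma}
\begin{proof}
Take equally spaced points $t_0=t^s<\dots<t^k=t_0+|I|/3$ and put $E_i=\eps+\sup_{t\ge t^i}\|e\|_i$. Integrating \eqref{energy} at order $i$ gives $\int_{t\ge t^i}\|e\|_{i+1}^2\le C_kR^2E_i^2$. Now multiply \eqref{energy} at order $i+1$ by a cutoff that increases from $0$ to $1$ on $[t^i,t^{i+1}]$, and integrate. This gives $E_{i+1}^2\le C_kR^4E_i^2$.
\end{proof}

\subsection{Fast oscillations of the surface}
Subscripts $X$ and $m$ on $G$ denote partial derivatives. At a point $(X,m)$ define
\[
B(\xi,\xi')=\big(G_X[\xi]+G_m[G\xi]\big)\xi',\qquad \cB_{X,m}(\xi,\xi')=B(\xi,\xi')-B(\xi',\xi).
\]
The bracket $\cB$ describes the quadratic effect of a small oscillation of the surface. For very small amplitudes the linear effect is much larger, so it has to be averaged out to an arbitrary order $K$.

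\begin{lemma}\label{lem:osc}
Let $\bar X$ be a smooth path of embeddings on $[0,T]$ and let $K,L\ge1$. There are $r$ and $C$ with the following property. Let $\tilde m$ and $\xi_l,\xi_l'$, $1\le l\le L$, be smooth on an interval $I\subset[0,T]$, with norms $|\cdot|_r$ at most $R$, where $R\ge2$. For $\omega\ge1$ and $0<a\le R^{-C}$ put
\begin{equation}\label{osc}
X(t)=\bar X(t)+a\zeta(t,\omega t),\qquad \zeta(t,\sigma)=\sum_{l=1}^L\Big(\xi_l(t)\cos l\sigma+\frac2l\,\xi_l'(t)\sin l\sigma\Big).
\end{equation}
Then $X$ is a path of embeddings, and there is a smooth $m^a$ with $\|m^a-\tilde m\|_s\le R^Ca$ and
\begin{equation}\label{oscest}
\Big\|\cR(X,m^a)-\cR(\bar X,\tilde m)+a^2\omega\sum_l\cB_{\bar X,\tilde m}(\xi_l,\xi_l')\Big\|_s\le R^C\big(a\omega^{-K}+a^2+a^3\omega\big)
\end{equation}
on $I$. Moreover, $m^a=\tilde m$ on every subinterval on which $\zeta$ vanishes.
\end{lemma}
\begin{proof}
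For large $C$, the path $X$ stays in any given $H^{s+3}$ neighborhood of the compact set $\bar X([0,T])$. We choose a neighborhood that consists of embeddings and on which the second derivatives of the operators in \eqref{ops} are bounded.

Let $\Psi(t,X,m)=\cA_gm+Q_g(m,m)+G(X,m)\partial_t\bar X$. Below, $\Psi$, $G$ and their derivatives are evaluated along $(\bar X,\tilde m)$, and $\cD=\partial_t+\omega\partial_\sigma$. We seek $m^a=\tilde m+am_1+a^2m_2$, with $m_i(t,\sigma)$ evaluated at $\sigma=\omega t$. If $m_1,m_2$ are bounded in $\cH^{s+2}$ by a power of $R$, Taylor's formula gives
\begin{align*}
\cR(X,m^a)-\cR(\bar X,\tilde m)={}&a\big\{\cD m_1-\Psi_X\zeta-\Psi_mm_1-G\cD\zeta\big\}\\
&+a^2\big\{\cD m_2-(G_X[\zeta]+G_m[m_1])\cD\zeta\big\}+O(a^2+a^3\omega).
\end{align*}
Here and below, $O(\cdot)$ refers to $\cH^s$, with a constant bounded by a power of $R$.

Let $\cI$ be the primitive in $\sigma$ with mean zero, acting on trigonometric polynomials with mean zero. Put
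\begin{gather*}
m_1=G\zeta+\sum_{i=1}^K\omega^{-i}z_i,\\
z_1=\cI\big(\Psi_X+\Psi_mG-\tfrac{d}{dt}G\big)\zeta,\qquad z_{i+1}=-\cI(\partial_t-\Psi_m)z_i .
\end{gather*}
The first brace then equals $\omega^{-K}(\partial_t-\Psi_m)z_K$. Next, the $\sigma$-mean of $B(\zeta,\partial_\sigma\zeta)$ is $\bar B=\sum_l\cB(\xi_l,\xi_l')$. Put $m_2=\cI\big(B(\zeta,\partial_\sigma\zeta)-\bar B\big)$. Since $m_1-G\zeta$ is of order $\omega^{-1}$, the second brace equals $-\omega\bar B+O(1)$.

The functions $z_i$ and $m_2$ arise from the data by finitely many operations, each of which loses finitely many derivatives and costs a power of $R$. This justifies the bounds used above and proves \eqref{oscest}. All these operations are local in $t$, which gives the last assertion.
\end{proof}

\subsection{The bracket of two surface waves}
Let $X$ be normalized. We call a variation \emph{horizontal} if
\[
\xi=\eta\bn+\dd X(\nabla\phi),\qquad \Delta_g\phi=-\kappa\eta .
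\]
For such $\xi$ we have $\int\kappa\eta=0$, and hence $D_X\hat X[\xi]=\xi$. Furthermore $h_X\xi=2(\eta H+\nabla^2\phi)$ is trace-free, and $\alpha_X\xi=0$.

\begin{lemma}\label{lem:bracket}
Let $\xi_1,\xi_2$ be horizontal, $h_i=h_X\xi_i$ and $\Omega=\PP_g(\xi_2\cdot\dd\xi_1-\xi_1\cdot\dd\xi_2)$. Then
\[
\cB_{X,m}(\xi_1,\xi_2)=\cO_m\Omega+\frac\mu2\,(h_1:\nabla h_2-h_2:\nabla h_1)-\mu\Div_g(h_1h_2-h_2h_1),
\]
where $(h_1:\nabla h_2)_k=h_1^{ij}\nabla_kh_{2,ij}$ and the divergence acts on the first index.
\end{lemma}
\begin{proof}
Since $\alpha_X\xi_i=0$, the terms with $G_m$ vanish, and so do those in which the coefficients of $\cO_m$ are differentiated. Second derivatives with respect to $X$ are symmetric and cancel in $\cB$. What remains is $\cO_m\Omega'$, with $\Omega'=D_X\alpha[\xi_1]\xi_2-D_X\alpha[\xi_2]\xi_1$, and the terms in which $\Div_g$ is differentiated.

Differentiating and antisymmetrizing the first relation in \eqref{alpha} gives $(\Omega')^\flat\equiv\xi_2\cdot\dd\xi_1-\xi_1\cdot\dd\xi_2$. The second relation says that $\cL_{\alpha_X\xi}{\rm vol}_g=D_X{\rm vol}_g[\xi]$. The same operation applied to it gives $\Div_g\Omega'=0$. Thus $\Omega'=\Omega$.

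Finally, let $g$ vary in a trace-free direction $h$. The Christoffel symbols vary by $\frac12(\nabla_ih_j^l+\nabla_jh_i^l-\nabla^lh_{ij})$. For a fixed symmetric $S$, the variation of $g^{ij}\nabla_iS_{jk}$ is therefore $-\nabla_i(h^{ij}S_{jk})-\frac12S^{ij}\nabla_kh_{ij}$. We use this with $(h,S)=(h_1,h_2)$ and $(h_2,h_1)$, and subtract.
\end{proof}

Now let $\bar X$ be a smooth path of normalized embeddings on $[0,T]$. Let $\chi,\theta\in C^\infty(M)$, with $\dd\theta\ne0$ on $\operatorname{supp}\chi$, and put $\nu=\dd\theta/|\dd\theta|$ there. For $N\ge1$ and a real function $\varphi(t)$ supported in $\operatorname{supp}\chi$, let $\Xi[\varphi]$ be the complex horizontal variation with
\[
\eta=\varphi e^{\ii N\theta}-\lambda\kappa,\qquad \lambda=\int\kappa\varphi e^{\ii N\theta}\Big/\int\kappa^2 .
\]
The denominator is positive, since no closed surface is minimal. We have
\[
e^{-\ii N\theta}\Delta_g(e^{\ii N\theta}\psi)=-N^2|\dd\theta|^2\psi+\ii N(2\nabla\theta\cdot\nabla\psi+\psi\Delta_g\theta)+\Delta_g\psi .
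\]
So $\Delta_g(e^{\ii N\theta}\psi)=-\kappa\varphi e^{\ii N\theta}$ can be solved recursively, up to any power of $N^{-1}$, by a finite sum $\psi=N^{-2}\kappa\varphi|\dd\theta|^{-2}+N^{-3}\psi_3+\dots$ supported in $\operatorname{supp}\chi$. Integration by parts shows that $\lambda$ decays faster than any power of $N$. By elliptic regularity, $\nabla\phi-\nabla(e^{\ii N\theta}\psi)$ is smaller than any given power of $N^{-1}$ in any given norm, if the sum is long enough. Consequently
\[
\Xi[\varphi]=e^{\ii N\theta}\big(\varphi\bn+O(N^{-1})\big),\qquad
h_{\bar X}\Xi[\varphi]=e^{\ii N\theta}\big(2\varphi(H-\kappa\,\nu\otimes\nu)+O(N^{-1})\big).
\]
These remainders are bounded in each norm $|\cdot|_r$ by $CN^{-1}|\varphi|_{r'}$, for some $r'=r'(r)$. We extend $\cB$ complex bilinearly and apply Lemma~\ref{lem:bracket} to $\overline{\Xi[\chi]}$ and $\Xi[\varphi]$. The exponentials cancel in every product. A factor $N$ appears only where a derivative falls on one exponential before the product is formed. This gives
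\begin{equation}\label{wave}
\begin{split}
\frac1{2N}\im\cB_{\bar X,m}\big(\overline{\Xi[\chi]},\Xi[\varphi]\big)
={}&\cO_m\big(-\PP_g(\chi\varphi\,\dd\theta)+O(N^{-1})\big)\\
&+2\mu\,c(\nu)\chi\varphi\,\dd\theta+O(N^{-1}).
\end{split}
\end{equation}
The remainders obey the same bounds and do not depend on $m$. The drag coefficient is
\begin{equation}\label{drag}
c(\nu)=|H-\kappa\,\nu\otimes\nu|^2=\bar c-2\kappa H^\circ(\nu,\nu),\qquad \bar c=|H|^2+(1-\tfrac2d)\kappa^2 .
\end{equation}

\subsection{Forces generated by brackets}
Fix finitely many charts of $M$, and cutoffs supported in them such that every point has a cutoff equal to $1$. Fix also a finite set $\mathsf Z\subset\R^d\setminus\{0\}$ on which no nonzero cubic form vanishes identically. Let $(\chi_i,\theta_i)$, $1\le i\le J$, list all pairs in which $\chi_i$ is one of the cutoffs and $\theta_i=z\cdot x$ near its support, with $z\in\mathsf Z$ and $x$ the chart coordinates. Let $c_i$ be the function \eqref{drag} for $\theta_i$, multiplied by a fixed cutoff that equals $1$ on $\operatorname{supp}\chi_i$. At each point of $M$ the map
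\[
Z:\R^J\to T_xM,\qquad Z\varphi=\sum_i\chi_i\varphi_i\nabla\theta_i,
\]
is onto. Put
\begin{gather*}
Z^+=Z^*(ZZ^*)^{-1},\qquad \Pi=I-Z^+Z,\qquad \sC=\operatorname{diag}(c_i),\\
W_0=Z\sC Z^+,\qquad W=Z\sC\Pi\sC Z^* .
\end{gather*}
Here $\Pi$ is the orthogonal projection onto $\ker Z$, the combinations of waves with no drift. The matrix $W$ measures the drag that such combinations exert.

\begin{lemma}\label{lem:W}
We have $\langle Wj,j\rangle\ge c\,|\kappa H^\circ|^2|j|^2$ for all $j\in T_xM$, where $c>0$ depends only on bounds for $g$ and $g^{-1}$.
\end{lemma}
\begin{proof}
Since $\ker Z$ is the orthogonal complement of the range of $Z^*$,
\[
\langle Wj,j\rangle=|\Pi\sC Z^*j|^2=\min_{y\in T_xM}\sum_i\chi_i^2\big(c_i\,\dd\theta_i(j)-\dd\theta_i(y)\big)^2 .
\]
Keep only the terms from one chart whose cutoff is $1$ at $x$. By \eqref{drag} they equal $|z|^{-4}p(z)^2$, $z\in\mathsf Z$, for the cubic form
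\[
p(z)=2\kappa H^\circ(z,z)\,z(j)+|z|^2z(y-\bar cj),
\]
with norms taken in $g$. By the choice of $\mathsf Z$, their sum controls the squared norm of $p$. The polynomial $|z|^2$ is irreducible over $\R$. So it does not divide $S(z,z)z(j)$ if $j\ne0$ and $S\ne0$ is symmetric and trace-free. By homogeneity and compactness, the distance of $S(z,z)z(j)$ from the multiples of $|z|^2$ is at least $c|S||j|$. Take $S=2\kappa H^\circ$.
\end{proof}

\begin{definition}\rm
A smooth path of embeddings, defined for $t\le T$ close to $T$, is \emph{nondegenerate} if for almost every $x\in M$ the function $t\mapsto\kappa H^\circ(t,x)$ does not vanish to infinite order at $T$. A smooth path $\bar X$ of normalized embeddings on $[0,T]$ is \emph{admissible} if there are $c,\Lambda_0,p_0>0$ such that, with $\Lambda=\Lambda_0\tau^{-p_0}$,
\begin{equation}\label{coer}
\int_M\Big(\tfrac14|\cL_jg|^2+\big\langle(\Lambda W-W_0)j,j\big\rangle\Big){\rm vol}_g\ge c\|j\|_1^2
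\end{equation}
for all $t<T$ and all vector fields $j\in H^1$.
\end{definition}

\begin{lemma}\label{lem:adm}
A nondegenerate path of normalized embeddings agrees near $T$ with an admissible path that is constant near $t=0$.
\end{lemma}
\begin{proof}
The identity $\frac12\int|\cL_jg|^2=\int(|\nabla j|^2+(\Div_gj)^2-\Ric(j,j))$ gives a Korn inequality that is uniform in $t$, cf.\ \cite{ORZ}. Hence
\[
\int\big(\tfrac14|\cL_jg|^2-\langle W_0j,j\rangle\big)\ge2c\|j\|_1^2-C\|j\|_0^2 .
\]
By the H\"older and Sobolev inequalities there is $\delta>0$ such that $C\|j\|_{L^2(M')}^2\le c\|j\|_1^2$ whenever $|M'|\le\delta$.

Let $M_l$ be the Borel set on which $\kappa H^\circ$ vanishes at $T$ to order exactly $l$. These sets cover almost all of $M$. Choose $l_0\ge1$ and compact subsets of $M_0,\dots,M_{l_0}$ whose union has a complement $M'$ with $|M'|\le\delta$. By Taylor's formula, $|\kappa H^\circ|\ge c'\tau^{l_0}$ on this union for $t$ in some interval $[T_0,T]$, where $0<T_0<T$. Lemma~\ref{lem:W} gives \eqref{coer} on $[T_0,T)$, with $p_0=2l_0$ and $\Lambda_0$ large.

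Finally, compose the path with a smooth nondecreasing map $[0,T]\to[T_0,T]$ that is constant near $0$ and is the identity near $T$. Since $W\ge0$, the new path satisfies \eqref{coer} after $\Lambda_0$ is increased.
\end{proof}

Along an admissible path the brackets approximate every force, with polynomial bounds.

\begin{lemma}\label{lem:span}
Let $\bar X$ be admissible and $L=2J$. Let $\tilde m$ and $f$ be smooth paths of classes on a compact interval $I\subset[0,T)$, and let $N\ge1$. Then there are smooth horizontal variations $\xi_l,\xi_l'$, $1\le l\le L$, a vector field $\Omega$ and a class $\rho$ such that
\begin{equation}\label{span}
\sum_l\cB_{\bar X,m}(\xi_l,\xi_l')=f+\iota_\Omega\dd(m-\tilde m)+\rho\qquad\text{for every smooth class }m,
\end{equation}
and $\xi_l'(t)=0$ whenever $f(t)=0$. For every $r$ there are $r'$ and $C$, independent of $I,\tilde m,f,N$, with the following property. If $R\ge2$ is a bound for $|\tilde m|_{r'}$, $|f|_{r'}$ and $\max_I\tau^{-1}$, then
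\[
|\Omega|_r+N|\rho|_r\le R^C,\qquad |\xi_l|_r+|\xi_l'|_r\le(RN)^C .
\]
\end{lemma}
\begin{proof}
For each $t$ we solve
\begin{equation}\label{ell}
\cT j:=\cO_{\tilde m}j+2\mu\big((\Lambda W-W_0)j\big)^\flat\equiv-f,\qquad \Div_gj=0 .
\end{equation}
Since $\dd\tilde m(j,j)=0$, the integral $\int(\cT j)(j)$ is $2\mu$ times the left-hand side of \eqref{coer}, however large $\tilde m$ is. The Lax--Milgram lemma on solenoidal $H^1$ fields gives a unique solution, with $\|j\|_1\le C\|f\|_1$.

The operator $\cT$ equals $j\mapsto\mu\,\delta_g\dd j^\flat$ plus terms of order zero, whose coefficients are bounded by powers of $R$. Elliptic regularity gives $\|j\|_{k+2}\le R^C(\|f\|_{\max(k,1)}+\|j\|_{k+1})$ for $k\ge0$. Thus $\cT(t)\PP_{g(t)}:\cH^{k+2}\to\cH^k$, $k\ge1$, is an isomorphism between fixed spaces. Its inverse and its $t$-derivatives are bounded by powers of $R$. Differentiating in $t$, we find that any given norm $|j|_r$ is bounded by a power of $R$, provided $r'$ is large.

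Put $\varphi=(Z^+-\Lambda\Pi\sC Z^*)j$. Each $\varphi_i$ contains the factor $\chi_i$, and
\[
Z\varphi=j,\qquad Z\sC\varphi=(W_0-\Lambda W)j .
\]
Sum \eqref{wave} over the triples $(\chi_i,\theta_i,\varphi_i)$. The result is
\[
\cO_m\Omega+2\mu\big((W_0-\Lambda W)j\big)^\flat+O(N^{-1}),\qquad \Omega=-j+O(N^{-1}).
\]
By \eqref{ell} this has the form of the right-hand side of \eqref{span}. The left-hand side of \eqref{wave} is the sum of the brackets of the two real pairs
\[
\big(\tfrac1{2N}\re\Xi[\chi_i],\ \im\Xi[\varphi_i]\big),\qquad \big(-\tfrac1{2N}\im\Xi[\chi_i],\ \re\Xi[\varphi_i]\big).
\]
We take these pairs as $(\xi_l,\xi_l')$. The stated bounds follow from those for $j$ and $\Xi$.
\end{proof}

\section{Exact controllability}\label{s:control}
Let $(\Gamma_0,\bu_0)$ be a state, $A_0=|\Gamma_0|$, and $X_0:M\to\Gamma_0$ a parametrization. Let $m_0$ be the class of $(\bu_0\circ X_0)\cdot\dd X_0$. A \emph{reference solution} is a pair $(\bar X,\bar m)$, defined for $t$ close to $T$, such that
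\begin{itemize}
\item $\bar X$ is a nondegenerate path of normalized embeddings, smooth up to $T$, and $\bar X(T)$ is isotopic to $X_0$;
\item $\bar m$ is moderate and $\cR(\bar X,\bar m)$ is negligible.
\end{itemize}
We construct in three stages an exact solution that starts from $(\Gamma_0,\bu_0)$ and differs negligibly from a given reference solution. By Lemma~\ref{lem:adm} we may assume that $\bar X$ is admissible on $[0,T]$ and constant near $0$.

\subsubsection*{Fast change of shape}
Let $Y(\sigma)$, $0\le\sigma\le1$, be a smooth path of embeddings from $X_0$ to $\bar X(0)$, constant near both ends. Let $\vartheta$ be smooth, with $\vartheta(\sigma)=\sigma$ near $0$ and $\vartheta=0$ near $1$. For small $\delta$ put
\[
X(t)=Y(t/\delta)+\delta\,\vartheta(t/\delta)\,\bu_0\circ X_0,\qquad 0\le t\le\delta .
\]
These maps are embeddings, and $X=\bar X$ near $t=\delta$. Since $\Div_\Gamma\bu_0=0$, we have $\partial_t\hat X(0)=\bu_0\circ X_0$. The $C^k$ norms of $g^{\pm1}$ and the integrals $\int_0^\delta\|\partial_tX\|_k\,dt$ are bounded independently of $\delta$. Apply Lemma~\ref{lem:stab} with $\tilde m=0$, whose residual is $-G(X,0)\partial_tX$. Both $\Theta$ and $E$ are bounded independently of $\delta$, so $E^2\delta<1$ for small $\delta$. The solution of \eqref{main} with initial value $m_0$ therefore exists on $[0,\delta]$. We fix such a $\delta$.

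\subsubsection*{Approximate control}
The second stage brings the class close to any target.

\begin{lemma}\label{lem:approx}
Let $I=[t',t'']\subset[0,T)$, let $m',m''$ be smooth classes, and let $\eps>0$. There is a smooth path $X$ on $I$, equal to $\bar X$ near both ends, such that the solution of \eqref{main} with $m(t')=m'$ exists on $I$ and $\|m(t'')-m''\|_s\le\eps$. Moreover, $\|X(t)-\bar X(t)\|_{C^1}\le\eps$ on $I$.
\end{lemma}
\begin{proof}
Let $\tilde m$ be the affine path from $m'$ to $m''$. Apply Lemma~\ref{lem:span} with $f=\cR(\bar X,\tilde m)$. Take $\vartheta\in C_c^\infty(t',t'')$ with $0\le\vartheta\le1$, and consider the averaged equation
\begin{equation}\label{avg}
\cR(\bar X,m)=\sum_l\cB_{\bar X,m}(\vartheta\xi_l,\vartheta\xi_l').
\end{equation}
By \eqref{span} it has the form \eqref{gen}, with $\alpha=\alpha_{\bar X}\partial_t\bar X+\vartheta^2\Omega$. So $\Theta$ is bounded independently of $N$ and $\vartheta$. The residual of $\tilde m$ in \eqref{avg} is $(1-\vartheta^2)f-\vartheta^2\rho$. It is small in $L^1(I;\cH^s)$ if $N$ is large and $\vartheta=1$ on most of $I$. By Lemma~\ref{lem:stab} we can fix $N$ and $\vartheta$ so that \eqref{avg} has a smooth solution $m^*$ on $I$ with $m^*(t')=m'$ and $\|m^*(t'')-m''\|_s\le\eps/2$.

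Now apply Lemma~\ref{lem:osc} to $m^*$ and $\vartheta\xi_l,\vartheta\xi_l'$, with $K=1$ and $a=\omega^{-1/2}$. By \eqref{oscest} and \eqref{avg}, $\|\cR(X,m^a)\|_s=O(\omega^{-1/2})$ as $\omega\to\infty$. The only unbounded part of $\partial_tX$ is $a\omega\,\partial_\sigma\zeta$, and it is horizontal at $\bar X$. Hence
\[
\alpha_X(a\omega\,\partial_\sigma\zeta)=a\omega(\alpha_X-\alpha_{\bar X})\partial_\sigma\zeta=O(a^2\omega)=O(1)\quad\text{in }C^s .
\]
Thus Lemma~\ref{lem:stab} applies to $(X,m^a)$ with constants independent of $\omega$. The exact solution exists on $I$ and stays within $O(\omega^{-1/2})$ of $m^a$. Since $m^a=m^*$ at both ends, a large $\omega$ gives the result.
\end{proof}

\subsubsection*{Convergence to the reference solution}
Choose $p\ge1$ with $\|\bar m\|_s^2=O(\tau^{-p})$. Put $t_n=T-n^{-1/p}$ and $I_n=[t_n,t_{n+1}]$. For large $n$,
\begin{equation}\label{steps}
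n^{-3}\le|I_n|\le n^{-1},\qquad \int_{I_n}\big(1+\|\bar m\|_s^2\big)\,dt\le C .
\end{equation}
On $I_n$, both $\tau^{-1}$ and each norm $|\bar m|_r$ are bounded by a power of $n$.

\begin{lemma}\label{lem:step}
Let $k\ge2s+4$. The following holds for every sufficiently large $\gamma$ and all $n\ge n(k,\gamma)$. Let $m_n$ be a smooth class with $\|m_n-\bar m(t_n)\|_s\le n^{-\gamma}$. Then there is a smooth path $X$ on $I_n$, equal to $\bar X$ near both ends, such that the solution of \eqref{main} with $m(t_n)=m_n$ exists on $I_n$ and
\begin{gather*}
|X-\bar X|_k\le n^{-k},\qquad \sup_{I_n}\|m-\bar m\|_s\le n^{-k},\\
\|m(t_{n+1})-\bar m(t_{n+1})\|_s\le(n+1)^{-\gamma-1}.
\end{gather*}
\end{lemma}
\begin{proof}
Put $\eps=n^{-\gamma}$ and $\bar f=\cR(\bar X,\bar m)$. Constants and exponents $C$ may depend on $k$, but not on $\gamma$, $n$ or $m_n$. Only finitely many norms $|\cdot|_r$ occur, and their orders are determined by $k$. Since $\bar f$ is negligible, $|\bar f|_r\le\eps^2$ on $I_n$ for these orders when $n$ is large.

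\emph{Step 1: smoothing.} Let $\bar m+e$ be the solution with the path $\bar X$ and the initial value $m_n$. By Lemma~\ref{lem:stab} and \eqref{steps}, it exists on $I_n$ and $\|e\|_s\le C\eps$. Let $I'$ be the last two thirds of $I_n$. Lemma~\ref{lem:smooth} bounds the space derivatives of $e$ on $I'$, and \eqref{err} then bounds its time derivatives. We obtain $|e|_r\le n^C\eps$ on $I'$.

Let $\vartheta$ decrease from $1$ to $0$ on $I_n$, with $\vartheta'$ supported in the interior of $I'$. We take it to be a rescaled copy of a fixed function. Put $\tilde m=\bar m+\vartheta e$. This path joins $m_n$ to $\bar m(t_{n+1})$, and \eqref{err} gives
\begin{equation}\label{cut}
\cR(\bar X,\tilde m)=\vartheta'e+(1-\vartheta)\bar f+\vartheta(1-\vartheta)Q_g(e,e).
\end{equation}
This vanishes outside $I'$. The last two terms are at most $n^C\eps^2$ in $\cH^s$.

\emph{Step 2: choice of the waves.} Apply Lemma~\ref{lem:span} on $I'$ to $\tilde m$ and $f=\eps^{-1}\vartheta'e$. Their norms are at most $n^C$. So we can take $N=n^C$ such that
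\[
\|\rho\|_s\le n^{-2},\qquad |\xi_l|_r+|\xi_l'|_r\le n^C .
\]
The $\xi_l'$ vanish wherever $\vartheta'$ does. We may therefore cut off the $\xi_l$ near the ends of $I'$ without changing the brackets.

\emph{Step 3: oscillation.} Apply Lemma~\ref{lem:osc} on $I'$ with
\[
K=2k+1,\qquad \omega=n^{\gamma/K},\qquad a=\omega^{-k-1}.
\]
Then $a^2\omega=\omega^{-K}=\eps$. The smallness condition on $a$ holds for large $\gamma$, and $a\omega^{-K}+a^2+a^3\omega\le3\eps/\omega$. Extend $(X,m^a)$ by $(\bar X,\tilde m)$ to $I_n$. By \eqref{span}, the brackets in \eqref{oscest} cancel the term $\vartheta'e$ in \eqref{cut}. For large $\gamma$ we get
\begin{gather*}
\|\cR(X,m^a)\|_s\le\eps n^{-2}+n^C(\eps^2+\eps/\omega)\le2\eps n^{-2},\\
|X-\bar X|_k\le n^Ca\omega^k=n^C/\omega\le n^{-k},\qquad \|m^a-\bar m\|_s\le C\eps+n^Ca\le\tfrac12n^{-k}.
\end{gather*}
Since $k\ge2s+4$, the metrics of $X$ are uniformly bounded in $C^{s+3}$, and $\alpha_X\partial_tX$ is uniformly bounded in $C^s$. By Lemma~\ref{lem:stab} and \eqref{steps}, the solution with the path $X$ exists on $I_n$ and $\|m-m^a\|_s\le Cn^{-\gamma-2}$. As $m^a(t_{n+1})=\bar m(t_{n+1})$, the assertions follow for large $n$.
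\end{proof}

We now let the exponents grow slowly. For all integers $\gamma\ge\gamma_0$, with $\gamma_0$ large, choose $k(\gamma)\to\infty$ such that Lemma~\ref{lem:step} applies to $(k(\gamma),\gamma)$. Choose strictly increasing integers $n_\gamma\ge n(k(\gamma),\gamma)$, with $n_*=n_{\gamma_0}$ so large that $t_{n_*}>\delta$. Lemma~\ref{lem:approx} on $[\delta,t_{n_*}]$ brings the solution within $n_*^{-\gamma_0}$ of $\bar m(t_{n_*})$. From then on we apply Lemma~\ref{lem:step} on each $I_n$, using the exponent $\gamma$ when $n_\gamma\le n<n_{\gamma+1}$. Each step gains one in the exponent, so it supplies the hypothesis of the next step.

This defines a smooth path $X$ and a smooth solution $m$ on $[0,T)$. Since $k(\gamma)\to\infty$, the difference $X-\bar X$ is negligible, and $\|m-\bar m\|_s$ decays faster than any power of $\tau$. It follows that $\cR(X,\bar m)$ is negligible. Lemma~\ref{lem:smooth} on the intervals $[t-\tau,t]$, with the path $X$ and $\tilde m=\bar m$, gives the same decay for every norm $\|m-\bar m\|_k$. Equation \eqref{err} extends it to the time derivatives. After replacing $X$ by $\hat X$, the three stages give the following result.

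\begin{proposition}\label{prop:ref}
Let $(\bar X,\bar m)$ be a reference solution. There are a smooth path $X$ of normalized embeddings on $[0,T]$ and a smooth solution $m$ of \eqref{main} on $[0,T)$ such that
\[
X(0)=X_0,\qquad \partial_tX(0)=\bu_0\circ X_0,\qquad m(0)=m_0,
\]
and both $X-\bar X$ and $m-\bar m$ are negligible.
\end{proposition}

\subsection{Arbitrary final states}
The final surface may be degenerate; it may be a round sphere, for example. A generic way of approaching it is still nondegenerate.

\begin{lemma}\label{lem:generic}
Let $Y(t)$ be a smooth path of embeddings, $\bn_1$ the normal of $Y(T)$, and $l\ge1$. There is $\psi\in C^\infty(M)$ with the following property. For the surfaces parametrized by $Y(t)+(t-T)^l\psi\bn_1$, the Taylor coefficients of order $l$ of $\kappa$ and of $H^\circ$ at $T$ are both nonzero almost everywhere on $M$.
\end{lemma}
\begin{proof}
The added term changes the coefficient of order $l$ of the shape operator by $-\nabla^2\psi-\psi H^2$. Let $\psi$ range over the polynomials of degree at most two on $\R^{d+1}$, composed with $Y(T)$. At any $x\in M$ we can achieve $\psi(x)=0$ with an arbitrary Hessian. The two coefficients at $x$ are therefore nonconstant affine functions of the polynomial, and each vanishes only on a null set of polynomials. By Fubini's theorem, almost every polynomial has the required property.
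\end{proof}

Such a path is nondegenerate. So is its normalization, because a dilation multiplies $\kappa H^\circ$ by a positive factor. We can now prove the main result.

\begin{theorem}\label{thm:control}
Let $d\ge2$, $\mu>0$ and $T>0$. Let $(\Gamma_0,\bu_0)$ and $(\Gamma_1,\bu_1)$ be states such that $\Gamma_0$ and $\Gamma_1$ are smoothly isotopic and have equal area. Then there are a normal force $b$ and a solution $(\Gamma(t),\bu,\pi)$ of \eqref{full}, all smooth on $[0,T]$, with embedded surfaces $\Gamma(t)$ and
\[
(\Gamma(0),\bu(0))=(\Gamma_0,\bu_0),\qquad (\Gamma(T),\bu(T))=(\Gamma_1,\bu_1).
\]
For this motion, $\bu_T$ is the unique smooth solution of \eqref{tang} with its initial value.
\end{theorem}
\begin{proof}
Let $X_1:M\to\Gamma_1$ be isotopic to $X_0$. Apply Lemma~\ref{lem:generic} with $l=2$ to $Y(t)=X_1+(t-T)\bu_1\circ X_1$, and let $\bar X$ be the normalization of the resulting path. It is nondegenerate and $\bar X(T)=X_1$. Since $\Div_\Gamma\bu_1=0$, also $\partial_t\bar X(T)=\bu_1\circ X_1$.

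Prescribe $\bar m(T)\equiv(\bu_1\circ X_1)\cdot\dd X_1$. Equation \eqref{main} with the path $\bar X$ determines all Taylor coefficients of $\bar m$ at $T$ recursively, and they are smooth classes. By Borel's lemma there is a smooth $\bar m$ with these coefficients. Its residual is smooth and vanishes to infinite order at $T$. Hence $(\bar X,\bar m)$ is a reference solution.

The pair $(X,m)$ from Proposition~\ref{prop:ref} is then smooth on $[0,T]$, and it gives a smooth solution of \eqref{tang}. At $t=0$ and $t=T$ the surface, the normal velocity and the class of $\bu_T$ are the prescribed ones. The class and the divergence $-\kappa V$ determine $\bu_T$. Define $b$ by \eqref{normal}. Uniqueness follows from \eqref{energy}.
\end{proof}

\begin{remark}\rm
The Canham--Helfrich bending force is normal and depends smoothly on the surface, so it can be absorbed in $b$. Theorem~\ref{thm:control}, and Theorem~\ref{thm:sing} below, therefore also hold for the fluid elastic membranes of \cite{WZZ,Membrane}. Viscosity cannot be dropped. For $\mu=0$, equation \eqref{pull} transports $\dd m$, and an irrotational flow stays irrotational under every motion.
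\end{remark}

\section{Singularities on moving three-dimensional surfaces}\label{s:sing}
Proposition~\ref{prop:ref} allows $\bar m$ to be unbounded. We use this for $d=3$. Consider functions of $(x,t)$, $t<T$, near $(0,T)\in\R^3\times\R$. A smooth function is \emph{tempered} if each of its derivatives is $O((|x|+\tau)^{-p})$ for some $p$, which may depend on the derivative. Such a function extends smoothly to $t=T$ for $x\ne0$. A function is \emph{flat} if it is smooth up to $t=T$ and vanishes to infinite order at the point $(0,T)$. The product of a flat and a tempered function is flat.

\begin{definition}\label{def:sing}\rm
A \emph{point singularity} is a solution of
\[
\partial_t\bU+(\bU\cdot\nabla)\bU+\nabla P=\mu\Delta\bU+\bF,\qquad \Div\bU=0,
\]
near $(0,T)$, such that $\bU$ is unbounded, $\bU$ and $P$ are tempered, and $\bF$ is flat.
\end{definition}

Fix a point singularity and a state $(\Gamma_0,\bu_0)$ in $\R^4$. The force $\bF$ is flat only at one point, so it need not be negligible. We first absorb its Taylor series at $t=T$ by means of the normal velocity. This requires a final surface that is flat at the singular point, but less flat than $\bF$.

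\subsection{The final surface}
Choose radii $\varrho_0<1$ and $\varrho_{k+1}\le\varrho_k/10$ such that all derivatives of $\bF$ of order at most $k$ are bounded at $(x,T)$ by $(|x|/2)^{2k+8}$ when $|x|\le2\varrho_k$. Define $\lambda(\varrho)$ as follows. It equals $3$ for $\varrho\ge\varrho_0$. As $\varrho$ decreases from $\varrho_k$ to $\varrho_k/10$, it rises from $k+3$ to $k+4$ by a fixed smooth step in $\log\varrho$ of slope at most one. It is constant between these steps. Put
\[
w(\varrho)=\exp\Big(-\int_\varrho^1\lambda(\varrho')\,\frac{d\varrho'}{\varrho'}\Big).
\]
Then $w$ is increasing and vanishes to infinite order at $0$. Each derivative of $w^{\pm1}$ is $O(w^{\pm1}\varrho^{-p})$ for some $p$. We have $w\ge\varrho^{k+4}$ on $[\varrho_{k+1},1]$, so every derivative of $\bF$ at $(x,T)$ is $O(w(|x|/2)^2)$. Moreover,
\[
w'/\varrho=\lambda w/\varrho^2,\qquad \varrho w''/w'=\lambda-1+\varrho\lambda'/\lambda\ge5/3 .
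\]
Hence the graph of $w(|x|)$ satisfies $|\kappa|\ge cw$ and $H^\circ\ne0$ for small $x\ne0$.

Choose coordinates in which a given point of $\Gamma_0$ is the origin and its tangent plane is $\R^3\times\{0\}$. Near the origin $\Gamma_0$ is the graph of a function of size $O(|x|^2)$. Using a cutoff at a small scale, replace this function by $w(|x|)$ near $0$. Then dilate about the origin to restore the area. The resulting surface $\Gamma_*$ is isotopic to $\Gamma_0$, and as close to it in $C^1$ as we wish. We may assume that the dilation factor lies in $[\frac12,2]$, and we keep the name $w$ for the dilated profile. All derivatives of $\bF$ at $(x,T)$ are then $O(w(|x|)^2)$.

Let $X_*:M\to\Gamma_*$ be the corresponding parametrization. We use $x$ as a coordinate on a small ball $B\subset M$, on which $X_*=(x,w(|x|))$ and $\kappa H^\circ\ne0$ for $x\ne0$. Fix $\chi\in C_c^\infty(B)$, with $\chi\ge0$ and $\chi=1$ near $0$. Let $\cW^i$ consist of the fields that are smooth on $M\setminus\{0\}$ and whose derivatives near $0$ are each $O(w^i|x|^{-p})$ for some $p$. These spaces are stable under differentiation, and $\cW^i\cW^{i'}\subset\cW^{i+i'}$. Elements of $\cW^1$ and $\cW^2$ are smooth on $M$ and vanish to infinite order at $0$. A subscript $*$ refers to $X_*$.

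\begin{lemma}\label{lem:div}
For every function $z\in\cW^2$ there are $\phi\in\cW^2$ and $\eta\in\cW^1$ with $-\Delta_*\phi+\kappa_*\eta=z$ and $\operatorname{supp}\eta\subset\operatorname{supp}\chi$.
\end{lemma}
\begin{proof}
Choose the constant $c$ so that $-\Delta_*\phi'=z-c\chi$ has a solution, and put $\phi=(1-\chi)\phi'$. The function $z+\Delta_*\phi$ vanishes outside $\operatorname{supp}\chi$ and equals $z$ near $0$. Since $\kappa_*\in\cW^1$ and $|\kappa_*|\ge c'w$ there, $\eta=(z+\Delta_*\phi)/\kappa_*$ belongs to $\cW^1$.
\end{proof}

\subsection{A singular reference solution}
For a purely normal parametrization, not yet normalized, \eqref{pull} reads
\begin{equation}\label{formal}
\begin{gathered}
\partial_tX=V\bn,\qquad \Div_gv+\kappa V=0,\qquad v=m^\sharp,\\
\partial_tm=-\iota_v\dd m-\dd q+\mu\Div_g(2VH+\cL_vg).
\end{gathered}
\end{equation}
Here $m$ is a one-form rather than a class. We solve \eqref{formal} on $M\setminus\{0\}$ in formal power series in $t-T$, with $X(T)=X_*$ and
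\begin{equation}\label{ansatz}
m=\chi\,\bU\cdot\dd x+m',\qquad q=\chi\big(P+\tfrac12|\bU|^2\big)+q'.
\end{equation}
A superscript $(l)$ denotes the coefficient of order $l$. Near $0$ write $X=(x+Y,X_4)$. We require
\begin{equation}\label{classes}
Y^{(l)},\ m'^{(l)},\ q'^{(l)}\in\cW^2,\qquad X_4^{(l)},\ V^{(l)}\in\cW^1 .
\end{equation}

Under \eqref{classes}, the coefficients of $g$ minus the Euclidean metric lie in $\cW^2$ near $0$. Those of $H$ and of the first three components of $\bn$ lie in $\cW^1$. The equation $\partial_tX=V\bn$ therefore determines $X^{(l+1)}$ from the coefficients of order at most $l$, in agreement with \eqref{classes}. The coefficients of $\bU$ and $P$ lie in $\cW^0$. Near $0$, the purely Euclidean terms in the other two equations add up to $0$ and to $\bF\cdot\dd x$, whose coefficients lie in $\cW^2$. Every other term has a factor in $\cW^2$, or two factors in $\cW^1$. These equations thus take the form
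\[
\Div_*m'^{(l)}+\kappa_*V^{(l)}=z_l,\qquad (l+1)\,m'^{(l+1)}=y_l-\dd q'^{(l)},\qquad y_l,z_l\in\cW^2 .
\]
Here $y_l$ depends only on the coefficients of $X,V,m'$ of order at most $l$. The function $z_l$ depends only on those of $X$ of order at most $l$ and those of $V,m'$ of order less than $l$.

Take $\psi$ from Lemma~\ref{lem:generic} for the constant path $X_*$ and $l=1$. At order zero, apply Lemma~\ref{lem:div} to $z_0-\kappa_*(1-\chi)\psi$, and set
\[
m'^{(0)}=-\dd\phi,\qquad V^{(0)}=(1-\chi)\psi+\eta .
\]
At order $l+1$, apply it to $z_{l+1}-\Div_*y_l/(l+1)$, and set
\[
q'^{(l)}=(l+1)\phi,\qquad m'^{(l+1)}=y_l/(l+1)-\dd\phi,\qquad V^{(l+1)}=\eta .
\]
This solves \eqref{formal} to all orders and respects \eqref{classes}.

All these coefficients are smooth on $M$. Borel's lemma gives smooth $X,m',q'$ with these Taylor series, and $X(t)$ is an embedding for $t$ close to $T$. By \eqref{classes}, the functions $X-(x,0)$, $m'$ and $q'$ are flat. Define $\bar m,\bar q$ by \eqref{ansatz}, and insert $X,\bar m,\bar q$ in the two equations in \eqref{pull}. Near $(0,T)$ the defects are sums of flat functions and of products of flat and tempered functions. So they are smooth on $M$ up to $t=T$. Their Taylor series at $T$ vanish for $x\ne0$, and by continuity everywhere. Hence the defects are negligible.

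In particular $\frac{d}{dt}|X(t)(M)|=\frac12\int\tr_gS$ is negligible, so $\bar X=\hat X$ differs negligibly from $X$. Since $\bar m$ is moderate, the defects remain negligible when $X$ is replaced by $\bar X$. For this path, the field $\bar v=(\bar m-\beta)^\sharp$ differs from $\PP_g\bar m-\alpha_{\bar X}\partial_t\bar X$ by the negligible field $\frac12\nabla\Delta_g^{-1}\tr_gS$. Therefore $\cR(\bar X,\bar m)$ is negligible.

The path $\bar X$ is nondegenerate. Indeed, $\kappa H^\circ\ne0$ at time $T$ on $B\setminus\{0\}$, and $V^{(0)}=\psi$ outside $\operatorname{supp}\chi$. Thus $\bar X$ and the class of $\bar m$ form a reference solution.

\begin{theorem}\label{thm:sing}
Let $d=3$, let $(\bU,P,\bF)$ be a point singularity at time $T>0$, let $(\Gamma_0,\bu_0)$ be any state, and let $x_*\in\Gamma_0$. Then there are embeddings $X(t):\Gamma_0\to\R^4$ and a normal force $b$, both smooth on $\Gamma_0\times[0,T]$, and a solution $(\bu,\pi)$ of \eqref{full} on $\Gamma(t)=X(t)(\Gamma_0)$, with the following properties.
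\begin{itemize}
\item[\rm(i)] $X(0)$ is the inclusion and $\bu(0)=\bu_0$. The maps $X(t)$ can be kept in any given $C^1$ neighborhood of the inclusion.
\item[\rm(ii)] $\bu\circ X$ and $\pi\circ X$ are smooth on $\Gamma_0\times[0,T]$ except at $(x_*,T)$.
\item[\rm(iii)] In the coordinates above, centered at $x_*$, the differences $\bu\circ X-(\bU,0)$ and $\pi\circ X-P$ are flat.
\end{itemize}
In particular, the unique smooth solution of the unforced tangential equations \eqref{tang} on $\Gamma(t)$ becomes unbounded at time $T$.
\end{theorem}
\begin{proof}
Take $M=\Gamma_0$ and apply Proposition~\ref{prop:ref} to the reference solution just constructed. For (i), choose $X_*$ close to $X_0$ in $C^1$, choose $T_0$ in Lemma~\ref{lem:adm} close to $T$, and use the linear isotopy in the first stage. The remaining perturbations are small in $C^1$ if $\delta$ is small, $\eps$ in Lemma~\ref{lem:approx} is small, and $n_*$ is large.

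The velocity $v=\PP_gm-\alpha_X\partial_tX$ differs negligibly from $\bar v$. So the one-form $v^\flat+\beta$ differs negligibly from $\bar m$. By \eqref{pull}, $\dd(q-\bar q)$ is negligible. We fix the free function of time in $q$ so that $q-\bar q$ has mean zero, and then $q-\bar q$ is negligible as well. Assertions (ii) and (iii) now follow from \eqref{ansatz}, together with $\bu\circ X=\partial_tX+\dd X(v)$ and $\pi=q-m(v)+\frac12|\bu|^2$.

It remains to check that $b$ is smooth at $(x_*,T)$. The functions $V$ and $H$ are flat, because $X-(x,0)$ is. Every term in \eqref{normal} is $H$ or a derivative of $V$, multiplied by tempered factors. Hence $b$ is flat.
\end{proof}

\begin{remark}\rm
The solution of \cite{OpenAI} has a smooth force that vanishes to infinite order at the singular point, and it satisfies $\|\bU(t)\|_{L^\infty}\ge c\,\tau^{-(1+\delta_0)/2}$ for some $\delta_0>0$; see \cite[Theorem~1.1]{LR2} and \cite[Corollary~1.3 and (1.13)]{LR3}. Any $\mu$ and $T$ are reached by rescaling and translating time.

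The requirement that $\bU$ and $P$ be tempered is not displayed in those theorems. We take it from the construction as presented in \cite{LR2}, and we do not reprove it. There the solution is an explicit heat flow outside a collapsing core. In the core it consists of profiles in similarity variables and of corrections whose amplitudes and frequencies are bounded by powers of the similarity scale.

With this input, Theorem~\ref{thm:sing} applies, for example, to a fluid at rest on the round sphere in $\R^4$. A smooth vibration of arbitrarily small amplitude and slope then drives $\|\bu_T(t)\|_{L^\infty}$ to infinity at the rate $\tau^{-(1+\delta_0)/2}$ or faster.
\end{remark}

\end{document}
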